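\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\Sp}{\mathbb S}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\p}{\partial}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\re}{Re}
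\DeclareMathOperator{\im}{Im}
\newcommand{\secref}[1]{\S\ref{#1}}

\begin{document}

\title[Relaxation for the half Landau--Lifshitz--Gilbert equation]
{Relaxation without bubbling for the half Landau--Lifshitz--Gilbert equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the half-wave maps equation with Gilbert damping on the circle, with values in $\Sp^2$ or in a complex Grassmannian. For every positive damping and all initial data in the scaling critical energy space $H^{1/2}$, we prove that the solution is global and converges exponentially fast, with all of its derivatives, to a single half-harmonic map. Thus no bubble forms, even at infinite time. The same conclusion holds for the Plateau flow into round spheres, where convergence was known only along subsequences and up to bubbles. We treat critical data by the symmetric kernel method of Cameron and Strain for the Peskin problem. We then show that the solution becomes meromorphic in a strip, and that its poles stay away from the real axis.
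\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

The half-wave maps equation is the continuum limit of a chain of classical spins with inverse square interaction \cite{ZS,LS}. Adding Gilbert damping gives the \emph{half Landau--Lifshitz--Gilbert equation}
\begin{equation}\label{e:vector}
\p_t u=\beta\, u\times\Lambda u+u\times(u\times\Lambda u),\qquad u(\cdot,t):\T\to\Sp^2 .
\end{equation}
Here $\T=\R/2\pi\mathbb Z$, $\Lambda=(-\p_x^2)^{1/2}$ and $\beta\in\R$. Time is normalized so that the damping coefficient is one, and weak damping corresponds to large $|\beta|$. For $\beta=0$ one obtains the heat flow for the half-harmonic maps of Da Lio and Rivi\`ere \cite{DR}, which Struwe \cite{Struwe} named the Plateau flow.

We will work with a matrix formulation that covers more targets. Fix $0<r<N$, and represent the Grassmannian of $r$-planes in $\C^N$ as
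\[
\Gr=\{U\in\C^{N\times N}:\ U^*=U,\ U^2=I,\ \dim\ker(U-I)=r\}.
\]
The projection onto the tangent space at $U$ is $X\mapsto\frac12(X-UXU)$. We consider
\begin{equation}\label{e:main}
\p_tU=(I+i\beta U)\,\cT[U],\qquad \cT[U]=-\tfrac12\big(\Lambda U-U(\Lambda U)U\big).
\end{equation}
For $N=2$, expansion in the Pauli matrices turns \eqref{e:main} into \eqref{e:vector}. The energy $\cE(U)=\frac12\|U\|_{\dot H^{1/2}}^2$ satisfies
\begin{equation}\label{e:energy}
\frac{d}{dt}\cE(U)=-\|\cT[U]\|_{L^2}^2=-\frac{1}{1+\beta^2}\|\p_tU\|_{L^2}^2 .
\end{equation}
The equilibria are the solutions of $\cT[U]=0$, that is, the half-harmonic maps.

For $\beta\ne0$ little is known about large data. Pu and Guo \cite{PG} constructed global weak solutions of fractional Landau--Lifshitz--Gilbert equations. Melcher and Sakellaris \cite{MS} obtained global strong solutions, and their asymptotics, on $\R^n$ with $n\le3$ for data small in $\dot H^{n/2}$. The undamped equation has a Lax pair \cite{GL1}, and G\'erard and Lenzmann proved its global well-posedness for rational data on $\R$ \cite{GL2} and in $H^{1/2}(\T)$ \cite{GL3}. Those results rest on isospectrality, which the damping destroys.

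For $\beta=0$, Wettstein \cite{W1,W2} developed the small energy theory. Struwe \cite{Struwe} constructed a global weak solution from any finite energy datum, for closed targets with parallelizable normal bundle, and Wright \cite{Wright} extended the uniqueness class. Struwe's solution is smooth apart from finitely many possible bubbling points. Along a suitable sequence $t\to\infty$ it converges to a half-harmonic map, again apart from finitely many points where bubbles may form. This leaves open whether the limit is independent of the sequence, and whether energy is lost in the limit. On the line, Sire, Wei and Zheng \cite{SWZ} constructed $\Sp^1$-valued solutions that bubble as $t\to\infty$, and conjectured that this cannot happen in finite time. For the harmonic map flow of surfaces, bubbling does occur \cite{CDY}, and convergence in its presence is a delicate matter \cite{Topping}.

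In this article we determine the large data dynamics of \eqref{e:main} on $\T$ for every $\beta$. Our starting point is the work of Cameron and Strain \cite{CS} on the Peskin problem, another critical quasilinear parabolic system of order one. They write that system with a symmetric kernel acting on differences. The top order errors then cancel in an $L^2$ estimate for the increments of the solution, and a slowly growing weight, as in Alazard and Nguyen \cite{AN}, closes the estimate for large critical data. Equation \eqref{e:main} has the same structure:
\begin{equation}\label{e:kernel}
\p_tU=\int_\T\cK(\alpha)\Big(\delta_\alpha U+\frac{i\beta}{4}\big[U+\tau_\alpha U,\,\delta_\alpha U\big]+\frac12U(\delta_\alpha U)^2\Big)\,d\alpha .
\end{equation}
Here $\tau_\alpha U=U(\cdot+\alpha)$, $\delta_\alpha U=\tau_\alpha U-U$ and $\cK(\alpha)=(4\pi\sin^2(\alpha/2))^{-1}$. Their method carries any finite energy datum to a smooth one in a short time. To follow the solution from there to $t=\infty$ we use a second formulation, in which $\Lambda$ is traded for a transport in a complex direction.

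\subsection{Scaling}
On the line, both \eqref{e:main} and $\cE$ are invariant under $U(x,t)\mapsto U(\lambda x,\lambda t)$, so the problem is energy critical. On $\T$, composition with a M\"obius transformation of the disc preserves the energy and the set of equilibria. Hence equilibria of a fixed energy can be arbitrarily concentrated, and \eqref{e:energy} does not by itself prevent a solution from drifting along them to scale zero.

\subsection{Notation}
We write $z=x+iy$, $\zeta=e^{iz}$ and $D=-i\p_z=\zeta\p_\zeta$. For functions on $\T$ we read $D=-i\p_x$. All functions are $2\pi$-periodic in $x$, and
\[
\av_yf=\frac1{2\pi}\int_0^{2\pi}f(x+iy)\,dx,\qquad \hat f_n=\av_0(fe^{-inx}),\qquad f^\sharp(z)=f(\bar z)^* .
\]
Matrices carry the Frobenius norm. We set $\langle f,g\rangle=\av_0\re\tr(fg^*)$, $\|f\|^2=\langle f,f\rangle$ and $\|f\|_{\dot H^s}^2=\sum|n|^{2s}|\hat f_n|^2$. Constants may always depend on $N$ and $\beta$.

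Let $H_+$ and $H_-$ be the subspaces of $L^2(\T;\C^N)$ with frequencies $n\ge0$ and $n<0$, and let $P_\pm$ be the orthogonal projections onto them. The Hankel operator of a matrix function $F$ is $\Gamma_Ff=P_-(Ff)$, for $f\in H_+$. Its block entries are $\hat F_{-j-l}$ with $j\ge1$ and $l\ge0$. So if $U$ is Hermitian then
\begin{equation}\label{e:hankel}
\cE(U)=\sum_{n>0}n|\hat U_{-n}|^2=\|\Gamma_U\|_{\HS}^2 .
\end{equation}
If $U$ takes values in $\Gr$ then $\Gamma_U$ is a contraction.

A \emph{weight} is a nondecreasing function $\mu:(0,\infty)\to[1,\infty)$ that tends to infinity. We put
\[
\|f\|_\mu^2=\int_{-\pi}^\pi\mu(|h|^{-1})^2\,\|\delta_hf\|^2\,\frac{dh}{h^2}.
\]

\subsection{Main results}

\begin{definition}
A \emph{strong solution} on $[0,T]$ is a $\Gr$-valued map $U\in C([0,T];H^{1/2})\cap L^2(0,T;H^1)$ that satisfies \eqref{e:main} in $L^2(\T\times(0,T))$. It is \emph{global} if this holds for every $T>0$.
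\end{definition}

\begin{theorem}[Relaxation]\label{t:main}
Let $\beta\in\R$ and $U_0\in H^{1/2}(\T;\Gr)$. Then \eqref{e:main} has a unique global strong solution with datum $U_0$, and it is smooth for $t>0$. Moreover there are a half-harmonic map $U_\infty$ and constants $C,c,\ell>0$ such that, for all large $t$, the maps $U(\cdot,t)$ and $U_\infty$ extend holomorphically to $|y|\le\ell$ and
\begin{equation}\label{e:conv}
\sup_{|y|\le\ell}|U(z,t)-U_\infty(z)|\le Ce^{-ct}.
\end{equation}
In particular $U(t)\to U_\infty$ exponentially in every $C^j(\T)$, and $\cE(U(t))\to\cE(U_\infty)$.
\end{theorem}

\begin{theorem}[Continuity]\label{t:cont}
For all $0<\tau<T$ and all $j$, the map $U_0\mapsto U$ is continuous from $H^{1/2}(\T;\Gr)$ to $C([0,T];H^{1/2})\cap C([\tau,T];H^j)$.
\end{theorem}

The Plateau flow into a submanifold $\mathcal N$ of a Euclidean space is $\p_tu=-\pi_u\Lambda u$, where $\pi_u$ is the orthogonal projection onto $T_u\mathcal N$.

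\begin{corollary}[Plateau flow]\label{c:plateau}
Let $\mathcal N$ be a round sphere $\Sp^n$ with $n\ge1$, a real or complex Grassmannian, or one of the matrix groups $\mathrm O(n)$ and $\mathrm U(n)$. Then the Plateau flow from any $u_0\in H^{1/2}(\T;\mathcal N)$ converges to a half-harmonic map as $t\to\infty$, exponentially in every $C^j(\T)$.
\end{corollary}

Struwe \cite[\S1]{Struwe} also asked whether the Plateau flow into a convex plane curve keeps a monotone parametrization monotone. For the circle we obtain the following answer.

\begin{corollary}[The Plateau condition]\label{c:mono}
There is a smooth diffeomorphism $u_0:\T\to\Sp^1$ whose Plateau flow fails to be monotone at some positive time. On the other hand, for every smooth $u_0:\T\to\Sp^1$ of degree one, $u(t)$ is a diffeomorphism for all large $t$.
\end{corollary}

\begin{remark}
The constants in \eqref{e:conv} depend on the solution, and we obtain them by compactness. By M\"obius invariance, $\ell$ has no lower bound in terms of the energy. The proof uses the compactness of $\T$ and the algebraic structure of the target. We make no claim about the line or about general targets.
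\end{remark}

\subsection{Overview of the proof}
The two eigenspaces of $U$ obey linear transport equations whose characteristics leave the real axis with vertical speed one. Away from the axis the coefficients are bounded a priori. So $U(\cdot,t)$ is meromorphic for $|y|<t$, and concentration can occur only if poles approach the axis. A winding number argument bounds the number of these poles, uniformly in time.

Suppose that $k$ poles are close to the axis, and let $L$ be the sum of their heights. We remove them by a conjugation $U=\Theta V\Theta^{-1}$, where $V$ is again $\Gr$-valued and is uniformly analytic. The central estimate is
\[
L'=k+\cE(V)-\cE(U)+O(L),\qquad k+\cE(V)-\cE(U)\ge0 .
\]
This keeps the poles off the axis on bounded time intervals, but it still allows $L\to0$ as $t\to\infty$. We exclude that in two steps. First we prove a \L ojasiewicz inequality that remains valid in the presence of bubbles, and which forces $L$ to decay exponentially. Then we compare the energy dissipated by $U$ with the energy dissipated by its regular part, and find that $L$ decays more slowly than every exponential. Hence $k=0$.

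Several of these tools have a history. Complex characteristics were used for scalar equations with a Hilbert transform by Castro and C\'ordoba \cite{CC}, among others. The matrix formulation and \eqref{e:hankel} are basic in \cite{GL1,GL2,GL3}, and the poles of rational half-wave maps were studied in \cite{BKL}. The factors of $\Theta$ are the classical Blaschke--Potapov factors (see \cite{Peller}), which also appear in Uhlenbeck's work \cite{Uhlenbeck}. The use of a \L ojasiewicz inequality near a bubble tree goes back to Topping \cite{Topping}.

\subsection{Outline}
The two formulations are derived in \secref{s:deriv}. The estimates in the critical space occupy \secref{s:critical}. We construct the meromorphic extension in \secref{s:mero} and study its poles in \secref{s:poles}. The limit $t\to\infty$ is treated in \secref{s:relax}. The main results are assembled in \secref{s:proof}.

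\section{Derivation of the two formulations}\label{s:deriv}

\subsection{The symmetric kernel}
We have
\begin{equation}\label{e:sym}
\Lambda f=-\int_\T\cK(\alpha)\,\delta_\alpha f\,d\alpha,\qquad
\langle\Lambda f,g\rangle=\frac12\int_\T\cK(\alpha)\langle\delta_\alpha f,\delta_\alpha g\rangle\,d\alpha ,
\end{equation}
where the first integral is a principal value. Since $U^2=I$, we have $U\delta_\alpha U+(\delta_\alpha U)U=-(\delta_\alpha U)^2$. Therefore
\[
\cQ[U]:=U\Lambda U+(\Lambda U)U=\int_\T\cK(\alpha)(\delta_\alpha U)^2\,d\alpha .
\]
This matrix is nonnegative and commutes with $U$. Equation \eqref{e:main} becomes
\begin{equation}\label{e:Q}
\p_tU+\Lambda U=\tfrac12U\cQ[U]-\tfrac{i\beta}2[U,\Lambda U].
\end{equation}
This is \eqref{e:kernel}, because $[U,\delta_\alpha U]=[\tau_\alpha U,\delta_\alpha U]$. Hardy's inequality gives
\begin{equation}\label{e:hardy}
\tr\cQ[U](x)=\int_\T\cK(\alpha)|\delta_\alpha U(x)|^2\,d\alpha\le C\|\p_xU\|^2 .
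\end{equation}

The precession term is of top order, and it dominates the damping when $|\beta|$ is large. It is controlled by the following cancellation. For Hermitian $W$ we have $\delta_\alpha[W,U]=[\delta_\alpha W,\tau_\alpha U]+[W,\delta_\alpha U]$ and $\tr([\delta_\alpha W,\tau_\alpha U]\,\delta_\alpha W)=0$. So \eqref{e:sym} and \eqref{e:hardy} give
\begin{equation}\label{e:cancel}
\begin{split}
|\langle W,i[U,\Lambda W]\rangle|=|\langle i[W,U],\Lambda W\rangle|
&=\frac12\Big|\int_\T\cK(\alpha)\langle i[W,\delta_\alpha U],\delta_\alpha W\rangle\,d\alpha\Big|\\
&\le C\|\p_xU\|\,\|W\|\,\langle\Lambda W,W\rangle^{1/2}.
\end{split}
\end{equation}

\subsection{The transport form}
For Hermitian $U$ define
\[
Z=Z_U=\sum_{n>0}n\hat U_ne^{inz}.
\]
This function is holomorphic for $|\zeta|<1$ and vanishes at $\zeta=0$. If $U$ takes values in $\Gr$ then $|\hat U_n|\le\sqrt N$, so for each $y_0>0$
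\begin{equation}\label{e:Z}
|Z|+|\p_zZ|\le C_{y_0}e^{-y}\qquad(y\ge y_0).
\end{equation}
On $\T$ we have $\Lambda U=2Z-DU$, and $DU$ anticommutes with $U$. Hence
\begin{equation}\label{e:riccati}
\cT[U]=DU-Z+UZU,\qquad \av_0\tr(ZU)=\cE(U).
\end{equation}

Let $E_\pm=\ker(U\mp I)$, and let $\xi_\pm$ be matrices whose columns form smooth local frames of $E_\pm$. For any first order derivative $\p$ we have $(\p U)\xi_\pm=(\pm I-U)\p\xi_\pm$. Thus $\cT[U]\xi_\pm=(\pm I-U)(D\mp Z)\xi_\pm$. Also $U(\pm I-U)=\mp(\pm I-U)$. It follows that \eqref{e:main} is equivalent to
\begin{equation}\label{e:transport}
\p_t\xi_\pm=\kappa_\pm(D\mp Z)\xi_\pm\mod E_\pm,\qquad \kappa_\pm=1\mp i\beta .
\end{equation}

\section{Estimates in the critical space}\label{s:critical}

This section follows the scheme of \cite{CS}. We begin with the estimate for differences.

\begin{lemma}\label{l:diff}
If $U$ and $\tilde U$ are strong solutions and $W=U-\tilde U$, then
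\begin{equation}\label{e:diff}
\frac d{dt}\|W\|^2+\|W\|_{\dot H^{1/2}}^2\le C\big(\|\p_xU\|^2+\|\p_x\tilde U\|^2\big)\|W\|^2 .
\end{equation}
In particular strong solutions are unique.
\end{lemma}

\begin{proof}
Subtract the two copies of \eqref{e:Q} and pair with $W$. The constraints give $UW+WU=W^2$ and $\tilde UW+W\tilde U=-W^2$. Hence
\[
\langle W,U\cQ[U]-\tilde U\cQ[\tilde U]\rangle=\tfrac12\langle W^2,\cQ[U]+\cQ[\tilde U]\rangle ,
\]
which we bound by \eqref{e:hardy}. The difference of the commutators is $[U,\Lambda W]+[W,\Lambda\tilde U]$. The second term contributes nothing, since $\tr(W[W,\Lambda\tilde U])=0$. For the first we use \eqref{e:cancel} and Young's inequality.
\end{proof}

\begin{lemma}\label{l:smooth}
A smooth datum has a smooth solution on a time interval whose length depends only on an upper bound for $\|U_0\|_{H^2}$. On this interval $\|U(t)\|_{H^j}\le C_j\|U_0\|_{H^j}$ for $j\ge2$. Every smooth solution satisfies
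\begin{equation}\label{e:high}
\frac d{dt}\|U\|_{\dot H^j}^2+\frac12\|U\|_{\dot H^{j+1/2}}^2\le C_j\|U\|_{H^1}^2\big(1+\|U\|_{\dot H^{3/2}}^2\big)\|U\|_{\dot H^j}^2\qquad(j\ge2).
\end{equation}
\end{lemma}

\begin{proof}
For an integer $\nu\ge1$, replace $\Lambda$ in \eqref{e:main} by the bounded multiplier $\Lambda_\nu$ with symbol $\psi(n)=\min(|n|,\nu)$. We write the resulting equation as
\begin{equation}\label{e:approx}
\p_tU=-\tfrac12\big(\Lambda_\nu U-U(\Lambda_\nu U)U\big)-\tfrac{i\beta}2[U,\Lambda_\nu U].
\end{equation}
This is an ordinary differential equation for Hermitian matrix functions in $H^j$. It preserves $\Gr$, because $U^2-I$ solves a homogeneous linear equation at each $x$. The kernel of $\Lambda_\nu$ is $(1-\cos\nu\alpha)\cK(\alpha)$, which lies between $0$ and $2\cK$. So \eqref{e:Q}--\eqref{e:cancel} hold with $\Lambda_\nu$ in place of $\Lambda$, uniformly in $\nu$.

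Apply $\p_x^j$ to \eqref{e:Q} and pair with $W=\p_x^jU$. The term $[W,\Lambda_\nu U]$ contributes zero, and \eqref{e:cancel} handles $[U,\Lambda_\nu W]$. For the other terms put $f_j=\sum|n|^j|\hat U_n|e^{inx}$. The remaining commutators have $L^2$ norm at most $C\|f_1f_j\|$, since $|n|^l|n'|^{j+1-l}\le|n||n'|^j+|n|^j|n'|$ for $1\le l\le j$. The bilinear symbol of $\cQ$ is $\psi(n)+\psi(n')-\psi(n+n')$, which is bounded by $2\min(|n|,|n'|)$. So $\|\p_x^j(U\cQ)\|\le C\|U\|_{H^1}\|f_1f_j\|$. As $\|U\|_{H^1}\ge1$, we obtain
\begin{equation}\label{e:high0}
\frac d{dt}\|W\|^2+\langle\Lambda_\nu W,W\rangle\le C\|U\|_{H^1}^2\|W\|^2+C\|U\|_{H^1}\|f_1f_j\|\,\|W\| .
\end{equation}

The bound $\|f_1f_j\|\le C\|U\|_{H^2}\|W\|$ now gives $\frac d{dt}\|U\|_{H^j}^2\le C_j\|U\|_{H^2}^2\|U\|_{H^j}^2$, uniformly in $\nu$. Gr\"onwall's inequality and the Arzel\`a--Ascoli theorem yield the first two claims. The proof of \eqref{e:high0} also applies to $\Lambda$ itself. Using instead
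\[
\|f_1f_j\|\le\|f_1\|_{L^4}\|f_j\|_{L^4}\le C\|U\|_{\dot H^{3/2}}\|U\|_{\dot H^{j+1/2}},
\]
we get \eqref{e:high}.
\end{proof}

Every compact subset of $H^{1/2}$ is bounded in $\|\cdot\|_\mu$ for some weight $\mu$. This is the de la Vall\'ee Poussin argument of \cite{AN,CS}. Indeed, choose $\eta_j\downarrow0$ so that $\int_{|h|<\eta_j}\|\delta_hf\|^2h^{-2}dh\le2^{-j}$ on the set, and let $\mu(|h|^{-1})^2=1+\#\{j:|h|<\eta_j\}$. Splitting \eqref{e:sym} at $|\alpha|=\eta$ also gives
\begin{equation}\label{e:split}
\|f\|_{\dot H^{1/2}}^2\le C\mu(\eta^{-1})^{-2}\|f\|_\mu^2+C\eta^{-1}\|f\|^2 .
\end{equation}

\begin{proposition}\label{p:critical}
Given a weight $\mu$ and $M>0$, there is $T_0>0$ with the following property. If $U$ is a smooth solution on $[0,T_0]$ and $\|U_0\|_\mu\le M$, then
\[
\int_0^{T_0}\|\p_xU\|^2\,dt\le1,\qquad \sup_{[0,T_0]}\|U\|_\mu\le CM,\qquad \sup_{[\tau,T_0]}\|U\|_{H^j}\le C_{j,\tau}
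\]
for all $j$ and all $\tau>0$.
\end{proposition}

\begin{proof}
Let $A(t)=\int_0^t\|\p_xU\|^2$. Lemma \ref{l:diff}, applied to $\tau_hU$ and $U$, gives
\[
\|\delta_hU(t)\|^2+\int_0^t\|\delta_h\Lambda^{1/2}U\|^2\le e^{CA(t)}\|\delta_hU_0\|^2 .
\]
We integrate in $h$ to get $\|U(t)\|_\mu^2+\int_0^t\|\Lambda^{1/2}U\|_\mu^2\le M^2e^{CA(t)}$. Then \eqref{e:split} with $f=\Lambda^{1/2}U$, together with \eqref{e:energy}, shows that
\[
A(t)\le C\mu(\eta^{-1})^{-2}M^2e^{CA(t)}+C\eta^{-1}M^2t .
\]
Choose $\eta$, and then $T_0\le1$, so small that $A(t)\le1$ implies $A(t)\le\frac12$ for $t\le T_0$. The first two bounds follow by continuity.

Dividing \eqref{e:diff} for $W=\delta_hU$ by $h^2$ and letting $h\to0$ gives
\[
\frac d{dt}\|\p_xU\|^2+\|U\|_{\dot H^{3/2}}^2\le C\|\p_xU\|^4 .
\]
There is a time in $(0,\tau/2)$ at which $\|\p_xU\|^2\le2/\tau$. So on $[\tau/2,T_0]$ the solution is bounded in $L^\infty H^1\cap L^2H^{3/2}$ in terms of $\tau$. By \eqref{e:high} and interpolation with $\|U\|=\sqrt N$, the function $q=\|U\|_{\dot H^j}^2$ satisfies $q'+cq^{1+1/(2j)}\le aq$ there, with $\int a\le C_{j,\tau}$. The superlinear term bounds $q$ on $[\tau,T_0]$ independently of $q(\tau/2)$.
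\end{proof}

\section{Meromorphic continuation}\label{s:mero}

From here to the end of \secref{s:relax}, $U$ is the smooth solution with a given smooth datum, and $[0,T)$ is its maximal interval of existence.

\begin{proposition}\label{p:extend}
The eigenspaces $E_\pm$ extend smoothly to $\{0\le y\le t<T\}$. For $0<y<t$ they have local frames $\xi_\pm$ that are holomorphic in $z$, smooth in $t$, and satisfy
\begin{equation}\label{e:frames}
\p_t\xi_\pm=\kappa_\pm(D\mp Z)\xi_\pm+\xi_\pm c_\pm
\end{equation}
with holomorphic matrices $c_\pm$.
\end{proposition}

\begin{proof}
Note that $\im(i\kappa_\pm)=1$. Let $g_\pm(y;x,s)$ solve the linear equation
\[
\p_yg_\pm=\mp\kappa_\pm Z(x+i\kappa_\pm y,\,s+y)\,g_\pm,\qquad g_\pm(0;x,s)=I,
\]
and define
\begin{equation}\label{e:char}
E_\pm(x+i\kappa_\pm y,\,s+y)=g_\pm(y;x,s)\,E_\pm(x,s).
\end{equation}
We drop the subscripts and extend a frame $\xi$ by the same formula. Then
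\begin{equation}\label{e:along}
(\p_t+i\kappa\p_z-i\bar\kappa\p_{\bar z})\xi=\mp\kappa Z\xi .
\end{equation}
On $y=0$, equation \eqref{e:transport} says that $(\p_t+i\kappa\p_z+i\kappa\p_{\bar z})\xi=\mp\kappa Z\xi$ modulo $E$. Since $\kappa+\bar\kappa=2$, the columns of $\p_{\bar z}\xi$ lie in $E$ when $y=0$. As $Z$ is holomorphic, $\p_{\bar z}\xi$ also solves \eqref{e:along}. So its columns lie in $E$ everywhere. By \eqref{e:along}, so do the columns of $\p_t\xi-\kappa(D\mp Z)\xi$.

Both properties are preserved under a smooth change of frame. Locally we may normalize $\xi$ so that one maximal square submatrix is the identity. Then $\p_{\bar z}\xi=0$, and \eqref{e:frames} follows.
\end{proof}

For $-t<y<0$ put $E_\pm(z,t)=E_\mp(\bar z,t)^\perp$. By Morera's theorem $E_\pm(\cdot,t)$ is holomorphic on $|y|<t$. With $\Xi=(\xi_+,\xi_-)$ and $J=\operatorname{diag}(I_r,-I_{N-r})$, the formula
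\[
U=\Xi J\Xi^{-1}
\]
extends $U(\cdot,t)$ meromorphically to this strip, and $U^\sharp=U$. By the \emph{poles} of $U$ we always mean the zeros of $\det\Xi$ with $y>0$, counted with multiplicity and modulo $2\pi$. They do not depend on the frames, and $\det\Xi\ne0$ on the real axis. Away from the poles, \eqref{e:main} holds for $0\le y<t$ by analytic continuation, with $\cT[U]$ given by \eqref{e:riccati}.

The next lemma is our source of compactness. Fix $s_0\in(0,T)$, and write $Y=t-s_0$.

\begin{lemma}\label{l:type}
There is an integer $m$ with the following property. For each $t\in(s_0,T)$ we can write $U=F/\Delta$, where $F$ and the scalar function $\Delta=\Delta^\sharp$ are holomorphic on $|y|<Y$. The function $\Delta$ is positive on $\T$, its zeros with $y>0$ are the poles of $U$ in that strip, and for every $\varepsilon>0$
\begin{equation}\label{e:type}
\av_0\Delta=1,\qquad |F|+|\Delta|\le C_\varepsilon e^{2m|y|}\quad\text{for }|y|\le Y-\varepsilon .
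\end{equation}
The constant $C_\varepsilon$ does not depend on $t$.
\end{lemma}

\begin{proof}
Choose a smooth nonvanishing section $p^0$ of the line bundle $\bigwedge^rE_+$ over $\T\times[0,T)$. Extend it to $y>0$ by applying $g_+$ as in \eqref{e:char}. Extend it to $y<0$ by applying $(g_-^*)^{-1}$, which maps $E_+(x,s)$ onto $(g_-E_-(x,s))^\perp$. At time $t$, its values on the circles $y=\pm Y$ come from characteristics that start at time $s_0$. Along these characteristics $|Z|+|\p_zZ|$ has a uniformly bounded integral. This follows from smoothness for small $y$, and from \eqref{e:Z} otherwise. So $g_\pm(Y;\cdot,s_0)$ and their inverses are bounded in $C^1(\T)$, and there is an integer $m$, independent of $t$, with
\begin{equation}\label{e:p0}
|\p_xp^0|\le m|p^0|\quad\text{on }y=\pm Y .
\end{equation}

Now fix $t$. Holomorphic line bundles on an annulus are trivial, so $\bigwedge^rE_+$ has a nonvanishing holomorphic section $p$ on $|y|<t$. Consider the harmonic function on $|y|\le Y$ that equals $\log|p|-\av_{\pm Y}\log|p|$ on $y=\pm Y$. It has mean zero on every circle, so it is the real part of a periodic holomorphic function $h$. After replacing $p$ by $e^{-h}p$, the length $|p|$ is constant on each boundary circle. Write $p=\chi p^0$ with $\chi$ continuous and nonvanishing. After multiplying $p$ by a power of $\zeta$ and by a constant, $\chi$ has winding number zero on every circle and $\av_0|p|^2=1$.

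The function $M(y)=\av_y\log|p|$ is convex because $\log|p|$ is subharmonic, and $M(0)\le0$ by Jensen's inequality. On the boundary circles,
\[
\p_y\log|p|=-\frac{\im(p^*\p_xp)}{|p|^2}=-\p_x\arg\chi-\frac{\im\big((p^0)^*\p_xp^0\big)}{|p^0|^2}.
\]
So \eqref{e:p0} gives $|M'(\pm Y)|\le m$, and convexity gives $|M'|\le m$ throughout. Hence $|p|=e^{M(\pm Y)}\le e^{mY}$ on the boundary circles, and
\[
|\hat p_n|\le\min\big(1,e^{(m-|n|)Y}\big).
\]
Summing the Fourier series, we get $|p|\le C_\varepsilon e^{m|y|}$ for $|y|\le Y-\varepsilon$.

Put $\Delta=p^\sharp p$ and $F=\Delta U$. On $\T$, the entries of $|p|^2$ times the orthogonal projection onto $E_+$ are fixed sesquilinear forms in $p$, namely the inner products of the contractions of $p$ with the coordinate vectors. So the entries of $F$ are fixed bilinear forms in $p$ and $p^\sharp$, and \eqref{e:type} follows. Finally, by the Cauchy--Binet formula, $\Delta$ is locally a nonvanishing multiple of $\det(\xi_+^\sharp\xi_+)$. The matrix $\xi_+^\sharp(z)$ is surjective with kernel $E_-(z)$. So this determinant is a nonvanishing multiple of $\det\Xi$.
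\end{proof}

\section{Control of the poles}\label{s:poles}

\begin{definition}
We say that $U(t)$ is \emph{$(\ell,k,K)$-admissible} if $4\ell<t$, if $U(t)$ has exactly $k$ poles $a_1,\dots,a_k$ with $0<y\le4\ell$, and if
\[
L:=\sum_{j=1}^k\im a_j\le\frac\ell2,\qquad |U|\le K\ \text{ on the \emph{band} }\ \ell\le y\le4\ell .
\]
\end{definition}

Constants may now depend on $\ell$, $k$ and $K$. For $\im a>0$ let
\[
b_a(z)=\frac{\sin\frac12(z-a)}{\sin\frac12(z-\bar a)}.
\]
This is a Blaschke factor in the variable $\zeta$, and its value at $\zeta=0$ is $e^{-\im a}$. If $\im a\le\ell/2$, then $|b_a|\ge c$ and $|b_a-1|+|Db_a|\le C\im a$ on the band. We put $b=\prod_jb_{a_j}$, so that
\begin{equation}\label{e:b}
\av_0|1-b|^2=2(1-e^{-L})\le2L .
\end{equation}

\begin{lemma}\label{l:factor}
Let $U=U(t)$ be admissible. Then $U=\Theta V\Theta^{-1}$, where $\Theta$ is a product of $k$ factors $I+(b_{a_j}-1)\pi_j$ and each $\pi_j$ is an orthogonal projection of rank one. The matrix $\Theta^{-1}\Xi$ is holomorphic and invertible for $0\le y\le4\ell$. The map $V$ is holomorphic with $|V|\le C$ on $|y|\le4\ell$, and it is $\Gr$-valued on $\T$. Moreover
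\begin{gather}
|\hat U_n-\hat V_n|\le CL\quad\text{for all }n,\label{e:weak}\\
|D\Theta|+|U-V|+|Z_U-Z_V|\le CL\quad\text{on the band}.\label{e:band}
\end{gather}
Finally, if $\Pi$ is the orthogonal projection of $H_+$ onto the $k$-dimensional space $H_+\ominus\Theta H_+$, then
\begin{equation}\label{e:Phi}
\Phi:=k+\cE(V)-\cE(U)\ \ge\ k-\|\Gamma_U\Pi\|_{\HS}^2\ \ge\ 0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\pi_1$ project onto a line orthogonal to the range of $\Xi(a_1)$. Then
\[
\big(I+(b_{a_1}-1)\pi_1\big)^{-1}\Xi=(I-\pi_1)\Xi+b_{a_1}^{-1}\pi_1\Xi
\]
is holomorphic, and its determinant has one zero fewer. After $k$ such steps we obtain $\Xi=\Theta\Xi_0$ with $\Xi_0$ invertible. Thus $V=\Xi_0J\Xi_0^{-1}$ is holomorphic for $0\le y\le4\ell$. Since $\Theta$ is unitary on $\T$, the map $V$ is $\Gr$-valued there and $V^\sharp=V$. On the band we have $|\Theta^{\pm1}-I|+|D\Theta|\le CL$, and so $|U-V|\le CL$. The maximum principle then bounds $V$.

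Let $W=U-V$. Since $\det\Theta=b$, the function $bW$ is holomorphic for $0\le y\le4\ell$. For $n\ge0$ we may therefore write
\[
\hat W_{-n}=\av_0\big((1-b)^2We^{inz}\big)+\av_{4\ell}\big((2-b)\,bWe^{inz}\big).
\]
Both terms are $O(L)$, the first by \eqref{e:b}. As $W$ is Hermitian on $\T$, this proves \eqref{e:weak}. The bound on $Z_U-Z_V$ follows by summation.

Multiplication by $\Theta$ is an isometry of $H_+$ whose range has codimension $k$. For $f\in H_+$,
\[
\Gamma_U(\Theta f)=P_-(\Theta Vf)=P_-(\Theta\,\Gamma_Vf).
\]
So \eqref{e:hankel} gives $\cE(U)=\|\Gamma_U\Pi\|_{\HS}^2+\|\Gamma_U\Theta\|_{\HS}^2\le\|\Gamma_U\Pi\|_{\HS}^2+\cE(V)$. Since $\Gamma_U$ is a contraction, \eqref{e:Phi} follows.
\end{proof}

We choose such a factorization at each admissible time. No regularity of this choice in $t$ will be needed. By \eqref{e:riccati}, \eqref{e:band} and Cauchy's estimate,
\begin{equation}\label{e:Ut}
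\p_tU=(I+i\beta V)\cT[V]+O(L)\quad\text{on }y=2\ell .
\end{equation}

\begin{proposition}\label{p:L}
If $U(t)$ is $(\ell,k,K)$-admissible on a time interval, then $L$ is $C^1$ there and
\begin{equation}\label{e:L}
|L'-\Phi|\le CL .
\end{equation}
In particular $L'\ge-CL$.
\end{proposition}

\begin{proof}
By \eqref{e:frames} we have $\p_t\Xi=(D\Xi-Z\Xi J)(I-i\beta J)+\Xi c$ with $c$ holomorphic. Take the trace of $\Xi^{-1}\p_t\Xi$, and insert $\Xi=\Theta\Xi_0$ at the time considered. Up to a holomorphic function, $\p_t\log\det\Xi$ equals
\[
\omega=\tr\big((I-i\beta V)\,\Theta^{-1}D\Theta\big)-\tr(ZU).
\]
The sum of the poles inside a small fixed circle is $\frac1{2\pi i}\oint z\,\p_z\log\det\Xi\,dz$. It is smooth in $t$, and an integration by parts shows that its derivative is $-\frac1{2\pi i}\oint\omega\,dz$. The function $\omega$ is periodic, and it is holomorphic on $0\le y\le2\ell$ away from the $a_j$. Adding up the circles and moving the contour, we get
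\[
L'=\re\av_0\omega-\re\av_{2\ell}\omega .
\]
On $\T$ both $V$ and $\Theta^{-1}D\Theta$ are Hermitian, so the term containing $\beta$ is purely imaginary. Also $\av_0\tr(\Theta^{-1}D\Theta)=\av_0(Db/b)=k$. By \eqref{e:riccati} we conclude that $\re\av_0\omega=k-\cE(U)$. On the other circle, \eqref{e:band} gives
\[
\av_{2\ell}\omega=-\av_{2\ell}\tr(Z_VV)+O(L)=-\cE(V)+O(L).\qedhere
\]
\end{proof}

\begin{lemma}\label{l:seq}
Every sequence $t_\nu\to T$ has a subsequence for which the following holds with some $\ell,k,K$ and some $\varepsilon,c>0$. The map $U(t)$ is $(\ell,k,K)$-admissible for $t\in I_\nu=[t_\nu-\varepsilon,t_\nu]$, we have $\sup_{I_\nu}L\to0$, and $|\Delta(\cdot,t_\nu)|\ge c$ on the band.
\end{lemma}

\begin{proof}
By Lemma \ref{l:type} we may assume that $F(\cdot,t_\nu)$ and $\Delta(\cdot,t_\nu)$ converge locally uniformly on $|y|<T-s_0$. The limit $\Delta_\infty$ has mean one, so its zeros are isolated. Choose $\ell$ with $6\ell<T-s_0$ such that $\Delta_\infty\ne0$ for $0<y\le6\ell$. By Hurwitz's theorem and the symmetry $\Delta^\sharp=\Delta$, the number $k$ of poles of $U(t_\nu)$ with $y\le6\ell$ is eventually constant, and their heights tend to zero. Also $U(\cdot,t_\nu)$ and its derivative are bounded on $\ell\le y\le5\ell$.

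Let $z$ be in the band and let $0\le s\le\varepsilon<\ell$. By \eqref{e:char} and \eqref{e:Z},
\[
E_\pm(z,t_\nu-s)=(I+O(\varepsilon))\,E_\pm(z+i\kappa_\pm s,t_\nu).
\]
These spaces are within $O(\varepsilon)$ of $E_\pm(z,t_\nu)$. For small $\varepsilon$ they are therefore uniformly transversal, which means that $|U|\le K$ on the band for $t\in I_\nu$. The poles move continuously and meet neither the band nor the axis. So exactly $k$ of them lie below the band throughout $I_\nu$. As long as $L\le\ell/2$ on $[t,t_\nu]$, Proposition \ref{p:L} gives $L(t)\le e^{C\varepsilon}L(t_\nu)$. Since $L(t_\nu)\to0$, this holds on all of $I_\nu$ for large $\nu$.
\end{proof}

\begin{corollary}\label{c:global}
We have $T=\infty$.
\end{corollary}

\begin{proof}
Suppose that $T<\infty$ and apply Lemma \ref{l:seq}. The fixed time $T-\varepsilon/2$ belongs to $I_\nu$ for large $\nu$. So $L(T-\varepsilon/2)=0$, and hence $k=0$. Then $U(t_\nu)=V(t_\nu)$ is bounded on a fixed strip, and so in $H^2$. Lemma \ref{l:smooth} extends the solution beyond $T$, a contradiction.
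\end{proof}

\section{Relaxation}\label{s:relax}

We now study the limit $t\to\infty$. Let $d=\lim_{t\to\infty}\cE(U(t))$.

\subsection{Limits along sequences}
We first show that each pole that reaches the axis in the limit carries exactly one unit of energy.

\begin{lemma}\label{l:limit}
In Lemma \ref{l:seq} we may assume in addition that $V(t_\nu)$ converges uniformly on $|y|\le3\ell$ to a half-harmonic map $U_\infty$. Then $U(t_\nu)\rightharpoonup U_\infty$ in $L^2(\T)$, and
\begin{equation}\label{e:count}
k+\cE(U_\infty)=d .
\end{equation}
\end{lemma}

\begin{proof}
Montel's theorem provides a limit $U_\infty$, and \eqref{e:weak} gives the weak convergence. By \eqref{e:energy} we have $\sup_{I_\nu}\|U(t)-U(t_\nu)\|\to0$. Together with \eqref{e:weak} and the bound on $V$, this shows that $V(t)\to U_\infty$ on $|y|\le3\ell$, uniformly for $t\in I_\nu$. Hence $\Phi\to k+\cE(U_\infty)-d$ uniformly on $I_\nu$. Integrating \eqref{e:L} over $I_\nu$ proves \eqref{e:count}.

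Integrating \eqref{e:Ut} over $I_\nu$, and using \eqref{e:band}, we find that $(I+i\beta U_\infty)\cT[U_\infty]=0$ on $y=2\ell$. The first factor is invertible because $U_\infty^2=I$. So the holomorphic function $\cT[U_\infty]$ vanishes identically.
\end{proof}

\subsection{A \L ojasiewicz inequality}

\begin{proposition}\label{p:loj}
There is a constant $C$ such that, for all large $t$,
\begin{equation}\label{e:loj}
\cE(U(t))-d\le C\big(\|\cT[U(t)]\|^2+e^{-2t}\big).
\end{equation}
\end{proposition}

\begin{proof}
It suffices to show that every sequence $t_\nu\to\infty$ has a subsequence along which \eqref{e:loj} holds with some constant. We take the subsequence from Lemma \ref{l:limit}, and write $U_\nu$, $Z_\nu$, $\cT_\nu$ for the quantities at time $t_\nu$.

\emph{Step 1: the tension on $y=2\ell$.} The function
\[
G=e^{4imz}\Delta^2\cT_\nu=e^{4imz}\big(\Delta\,DF-F\,D\Delta-\Delta^2Z_\nu+FZ_\nu F\big)
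\]
is holomorphic for $0\le y<Y$. By \eqref{e:type} and \eqref{e:Z}, it is bounded on $y=Y-2$ uniformly in $\nu$, and $\|G\|\le C\|\cT_\nu\|$. So $|\hat G_n|\le C\|\cT_\nu\|$ for $n\ge0$, and $|\hat G_n|\le Ce^{-|n|(Y-2)}$ for $n<0$. Since $|\Delta|\ge c$ on the band, summing the Fourier series gives
\begin{equation}\label{e:eps}
\epsilon_\nu:=\sup_{y=2\ell}|\cT_\nu|\le C\big(\|\cT_\nu\|+e^{-t_\nu}\big).
\end{equation}

\emph{Step 2: a comparison map.} The function $Z_\nu/\zeta$ is holomorphic in the unit disc. So the linear system
\[
DA_\nu=Z_\nu B_\nu,\qquad DB_\nu=Z_\nu A_\nu,\qquad (A_\nu,B_\nu)=(U_\nu,I)\ \text{ at }z=2i\ell
\]
has a holomorphic solution on $|\zeta|<1$. We have $Z_\nu\to Z_\infty=Z_{U_\infty}$ locally uniformly in the disc, and $U_\nu\to U_\infty$ on $y=2\ell$. Hence $(A_\nu,B_\nu)$ converges locally uniformly to the corresponding solution $(A_\infty,B_\infty)$.

Since $\cT[U_\infty]=0$, we have $D(A_\infty-U_\infty B_\infty)=-U_\infty Z_\infty(A_\infty-U_\infty B_\infty)$. So on $y=2\ell$ we get $A_\infty=U_\infty B_\infty$ and $DB_\infty=Z_\infty U_\infty B_\infty$. In particular $B_\infty$ is invertible there. The number of zeros of $\det B_\infty$ in the disc $\mathcal D=\{|\zeta|<e^{-2\ell}\}$ is
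\[
\av_{2\ell}D\log\det B_\infty=\av_{2\ell}\tr(Z_\infty U_\infty)=\cE(U_\infty).
\]
For large $\nu$ the same count holds for $\det B_\nu$, and $\tilde U_\nu=A_\nu B_\nu^{-1}$ is uniformly bounded on $y=2\ell$. It solves $D\tilde U_\nu-Z_\nu+\tilde U_\nu Z_\nu\tilde U_\nu=0$. We compare with \eqref{e:riccati} and apply Gr\"onwall's inequality in $x$, starting from $z=2i\ell$. This yields
\begin{equation}\label{e:compare}
|U_\nu-\tilde U_\nu|\le C\epsilon_\nu\quad\text{on }y=2\ell .
\end{equation}

\emph{Step 3: the Hankel operator.} As in Lemma \ref{l:factor}, there is a product $\tilde\Theta$ of $\cE(U_\infty)$ elementary factors such that $\tilde\Theta^{-1}B_\nu$ is holomorphic and invertible on $\overline{\mathcal D}$. For a zero at the origin we use the Blaschke factor $\zeta$. By \eqref{e:count}, the space $\mathcal S=\Theta H_+\cap\tilde\Theta H_+$ has codimension at most $d$ in $H_+$.

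If $f\in\mathcal S$, then $U_\nu f$ has no poles in $0<y\le2\ell$, and $\tilde U_\nu f$ has none in $\overline{\mathcal D}$. So for $n\ge1$,
\[
\av_0(U_\nu fe^{inz})=\av_{2\ell}\big((U_\nu-\tilde U_\nu)fe^{inz}\big).
\]
In other words $\Gamma_{U_\nu}=\Gamma_R$ on $\mathcal S$, where $\hat R_{-n}=\av_{2\ell}((U_\nu-\tilde U_\nu)e^{inz})$. By \eqref{e:compare} we have $|\hat R_{-n}|\le C\epsilon_\nu e^{-2\ell n}$. On $\mathcal S^\perp$ we use that $\Gamma_{U_\nu}$ is a contraction. Therefore
\[
\cE(U_\nu)=\|\Gamma_{U_\nu}\|_{\HS}^2\le d+\|\Gamma_R\|_{\HS}^2\le d+C\epsilon_\nu^2 ,
\]
and \eqref{e:eps} completes the proof.
\end{proof}

By \eqref{e:energy} and \eqref{e:loj}, the nonnegative quantity $\cE(U(t))-d$ decays exponentially. Also $\int_t^{t+1}\|\p_tU\|\le C(\cE(U(t))-d)^{1/2}$. So $U(t)$ converges in $L^2$, the map $U_\infty$ of Lemma \ref{l:limit} does not depend on the sequence, and
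\begin{equation}\label{e:L2}
\|U(t)-U_\infty\|\le Ce^{-ct}.
\end{equation}

\subsection{Absence of bubbles}

\begin{proposition}\label{p:nobubble}
There are $\ell$ and $K$ such that $U(t)$ is $(\ell,0,K)$-admissible for all large $t$.
\end{proposition}

\begin{proof}
\emph{Step 1: uniform admissibility.} By \eqref{e:count}, the number $k=d-\cE(U_\infty)$ is the same for all sequences. Order the poles of $U(t)$ by height, and assign height $+\infty$ to those that do not exist. By Lemma \ref{l:seq}, the first $k$ heights tend to zero, and there is $\ell>0$ such that the next one eventually exceeds $5\ell$. By Hurwitz's theorem, no limit of $\Delta(\cdot,t)$ along a sequence $t\to\infty$ vanishes on the band. So \eqref{e:type} bounds $U$ there. Thus $U(t)$ is $(\ell,k,K)$-admissible for all large $t$. By \eqref{e:weak} and \eqref{e:L2},
\[
L\to0,\qquad V\to U_\infty\ \text{ uniformly on }|y|\le3\ell,\qquad \Phi\to0 .
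\]
Assume for a contradiction that $k\ge1$, so that $L>0$. Below, $o(1)$ refers to $t\to\infty$.

\emph{Step 2: an additive splitting.} Let $\rho$ be the sum of the principal parts of $U$ at the points $e^{ia_j}$, in the variable $\zeta$. On $\T$ it has only negative frequencies. Put
\[
\sigma=\rho+\rho^\sharp,\qquad v=U-\sigma .
\]
Then $v=v^\sharp$ is holomorphic on $|y|\le4\ell$, and $\sigma$ is holomorphic on $|\zeta|\le e^{-\ell}$. Hence
\begin{equation}\label{e:v}
\hat v_0=\hat U_0,\qquad \hat v_{-n}=\av_{4\ell}(Ue^{inz})\quad(n\ge1).
\end{equation}
These formulas show that $v$ is smooth in $t$. With \eqref{e:weak} and \eqref{e:band}, they also give
\begin{equation}\label{e:vV}
|v-V|\le CL\ \text{ on }|y|\le3\ell,\qquad |\hat\sigma_n|\le CL\ \text{ for all }n .
\end{equation}

\emph{Step 3: the size of $\sigma$.} We claim that for large $t$
\begin{equation}\label{e:sigma}
cL\le\|\sigma\|^2\le Ce^{-ct}.
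\end{equation}
Let $f$ be in the range of $\Pi$. Since $\Gamma_U$ is a contraction, \eqref{e:Phi} gives $\|\Gamma_Uf\|^2\ge(1-\Phi)\|f\|^2$. Since $f\perp\Theta H_+$, we have $|\hat f_n|\le\|\Theta-I\|\,\|f\|\le C\sqrt L\,\|f\|$ for all $n\ge0$. As $v$ is bounded on a strip, it follows that $\|\Gamma_vf\|\le C\sqrt L\,\|f\|$. Thus $\Gamma_\rho=\Gamma_U-\Gamma_v$ satisfies $\|\Gamma_\rho f\|\ge\frac12\|f\|$ for large $t$.

Because $U\Theta=\Theta V$, the product $\rho\Theta$ has no poles in the disc. So $\Gamma_\rho$ vanishes on $\Theta H_+$. For a constant unit vector $e\in\C^N$ we obtain
\[
\|\rho e\|^2=\|\Gamma_\rho\Pi e\|^2\ge\tfrac14\|\Pi e\|^2=\tfrac14\big(1-|\Theta_0^*e|^2\big),
\]
where $\Theta_0$ is the value of $\Theta$ at $\zeta=0$. Since $\det\Theta_0=e^{-L}$, some unit vector has $|\Theta_0^*e|\le e^{-L/N}$. This proves the lower bound in \eqref{e:sigma}. Next, \eqref{e:L2} and \eqref{e:vV} give
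\[
\|\sigma\|^2=\langle\sigma,U-U_\infty\rangle-\langle\sigma,v-U_\infty\rangle\le Ce^{-ct}\|\sigma\|+o(1)L .
\]
The lower bound lets us absorb the last term, and the upper bound follows.

\emph{Step 4: time derivatives.} By \eqref{e:v}, $\rho_t$ is the sum of the principal parts of $\p_tU$. Since $(\det\Xi)^2\p_tU$ is holomorphic, $b^2\rho_t$ is holomorphic in the disc. So on $\T$ the function $\rho_t$ has only negative frequencies, while $b^2\rho_t$ has only nonnegative ones. Up to sign, each nonzero Fourier coefficient of either function is therefore a coefficient of $(1-b^2)\rho_t$. By \eqref{e:b} these are bounded by $C\sqrt L\,\|\rho_t\|$. We sum the Fourier series of $b^2\rho_t$ and of $\rho_t^\sharp$ on $y=2\ell$, where $|b|\ge c$, and find
\begin{equation}\label{e:sigmat}
\sup_n|\widehat{(\sigma_t)}_n|+\sup_{y=2\ell}|\sigma_t|\le C\sqrt L\,\|\sigma_t\| .
\end{equation}
Put $X=(I+i\beta V)\cT[V]$ and $\eta=L+\sqrt L\,\|\sigma_t\|$. Then $X=X^\sharp$, and $X\to0$ uniformly on $|y|\le2\ell$. By \eqref{e:Ut}, \eqref{e:sigmat}, reflection and the maximum principle,
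\begin{equation}\label{e:vt}
v_t=X+R,\qquad |R|\le C\eta\ \text{ on }|y|\le2\ell .
\end{equation}

\emph{Step 5: an almost monotone quantity.} For Hermitian $w$ define
\[
\cG(w)=\cE(w)-\tfrac14\langle\cQ[U_\infty],\,w^2-I\rangle .
\]
This functional agrees with $\cE$ on $\Gr$-valued maps. Its gradient is
\[
\nabla\cG(w)=\Lambda w-\tfrac14\big(\cQ[U_\infty]w+w\cQ[U_\infty]\big),
\]
which vanishes at $w=U_\infty$. So $\nabla\cG$ is $o(1)$ on the segment between $V$ and $v$. Let
\[
\Psi=k+\cG(v)-\cE(U).
\]
By \eqref{e:vV} we have $\Psi=\Phi+o(1)L$. Hence $\Psi\to0$, and \eqref{e:Phi} gives
\begin{equation}\label{e:Psi}
\Psi\ge-o(1)L .
\end{equation}

Since $X$ is tangent to $\Gr$ at $V$, we have $\langle\nabla\cG(V),X\rangle=\langle\Lambda V,X\rangle=-\|X\|^2/(1+\beta^2)$. So \eqref{e:vV} and \eqref{e:vt} give
\[
(1+\beta^2)\frac d{dt}\cG(v)=-\|X\|^2+o(1)\eta .
\]
We combine this with \eqref{e:energy}, in which $\p_tU=X+R+\sigma_t$:
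\[
(1+\beta^2)\Psi'=\|R+\sigma_t\|^2+2\langle X,R+\sigma_t\rangle+o(1)\eta .
\]
By \eqref{e:sigmat} and \eqref{e:vt} the middle term is $o(1)\eta$. Also $\eta\le2L+\|\sigma_t\|^2$ and $\|R\|^2\le CL(L+\|\sigma_t\|^2)$. For large $t$ we conclude that
\begin{equation}\label{e:Psit}
(1+\beta^2)\Psi'\ge\tfrac14\|\sigma_t\|^2-o(1)L .
\end{equation}

\emph{Step 6: conclusion.} Let $S(t)=\int_t^\infty\|\sigma\|^2$. By \eqref{e:sigma}, $S$ is positive and decays exponentially. Fix $0<\epsilon\le\frac14$. We integrate \eqref{e:Psit} over $[t,\infty)$, and use \eqref{e:Psi} and the lower bound in \eqref{e:sigma}. For large $t$ this gives
\[
\int_t^\infty\|\sigma_t\|^2\le\epsilon^2\big(\|\sigma(t)\|^2+S(t)\big).
\]
Therefore
\[
\|\sigma(t)\|^2\le2\int_t^\infty\|\sigma\|\,\|\sigma_t\|\le2\epsilon\big(\|\sigma(t)\|^2+S(t)\big),
\]
and so $-S'\le4\epsilon S$ for large $t$. Thus $S(t)\ge c_\epsilon e^{-4\epsilon t}$ for every small $\epsilon>0$. This contradicts the exponential decay of $S$. Hence $k=0$.
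\end{proof}

\section{Proof of the main theorems}\label{s:proof}

\begin{proof}[Proof of Theorems \ref{t:main} and \ref{t:cont}]
Uniqueness is Lemma \ref{l:diff}. Suppose first that $U_0$ is smooth. The solution is global by Corollary \ref{c:global}. By Proposition \ref{p:nobubble} and Lemma \ref{l:factor}, for large $t$ it is holomorphic and uniformly bounded on $|y|\le4\ell$. Together with \eqref{e:L2}, this bounds the $n$-th Fourier coefficient of $U(t)-U_\infty$ by
\[
C\min\big(e^{-ct},e^{-4\ell|n|}\big)\le Ce^{-ct/2}e^{-2\ell|n|},
\]
and \eqref{e:conv} follows.

Now let $U_0\in H^{1/2}(\T;\Gr)$. Smooth maps are dense in $H^{1/2}(\T;\mathcal N)$ for every closed manifold $\mathcal N$ \cite{BN}. Take any smooth $\Gr$-valued $U_0^\nu\to U_0$ in $H^{1/2}$, and let $U^\nu$ be the global smooth solutions. The data form a precompact set, so they are bounded in $\|\cdot\|_\mu$ for some weight. Proposition \ref{p:critical} then gives uniform bounds on a common interval $[0,T_0]$. By Lemma \ref{l:diff} the sequence is Cauchy in $C([0,T_0];L^2)$. By \eqref{e:split} it is Cauchy in $C([0,T_0];H^{1/2})$, and by interpolation in $C([\tau,T_0];H^j)$. The limit $U$ is a strong solution, and it is smooth for $t>0$. Applying the smooth case from time $T_0$ completes the proof of Theorem \ref{t:main}.

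Given $T>T_0$, we can propagate the convergence $U^\nu\to U$ in every $H^j$ from $T_0$ to $T$. Indeed, Lemmas \ref{l:diff} and \ref{l:smooth} and interpolation do this in steps whose length depends only on $\sup_{[T_0,T]}\|U\|_{H^2}$. This proves Theorem \ref{t:cont} along sequences of smooth data. For a general convergent sequence, approximate each of its terms by a smooth datum and use a diagonal argument.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:plateau}]
Let $\cV$ be a real space of Hermitian matrices such that $UXU\in\cV$ whenever $U,X\in\cV$. For $\beta=0$, equation \eqref{e:approx} preserves $\cV$. By the approximation arguments above, so does \eqref{e:main}. On $\Gr\cap\cV$ the tangential projection is still $X\mapsto\frac12(X-UXU)$. So \eqref{e:main} restricts to the Plateau flow into $\Gr\cap\cV$, and Theorem \ref{t:main} applies.

Up to a constant rescaling of the metric, each listed target has this form. For $\Sp^n$, let $\cV$ be spanned by Hermitian matrices $\gamma_0,\dots,\gamma_n$ with $\gamma_j\gamma_l+\gamma_l\gamma_j=2\delta_{jl}I$. For the Grassmannians take the real symmetric or the Hermitian matrices. For $\mathrm O(n)$ and $\mathrm U(n)$ take the matrices $\left(\begin{smallmatrix}0&g\\g^*&0\end{smallmatrix}\right)$, with $g$ real or complex.
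\end{proof}

\begin{proof}[Proof of Corollary \ref{c:mono}]
Write $u=e^{i\theta}$ and $w=\p_x\theta$. The flow reads $\p_t\theta=\int_\T\cK(\alpha)\sin(\delta_\alpha\theta)\,d\alpha$. As in \cite{CS}, the derivative solves an equation with a symmetric kernel:
\[
\p_tw=\int_\T\cK(\alpha)\cos(\delta_\alpha\theta)\,\delta_\alpha w\,d\alpha .
\]
Let $w_0\ge0$ consist of two narrow smooth bumps, one of mass $3\pi/2$ at $x=\pi/3$ and one of mass $\pi/2$ at $x=\pi$. Then $w_0(0)=0$. As the widths tend to zero,
\[
\p_tw(0,0)=\int_0^{2\pi}\cK(\alpha)\,\p_\alpha\sin\big(\theta_0(\alpha)-\theta_0(0)\big)\,d\alpha\ \longrightarrow\ \cK(\pi)-\cK(\pi/3)=-\frac3{4\pi}.
\]
So for sufficiently narrow bumps, $w(0,t)<0$ at some small $t>0$. By Theorem \ref{t:cont} this persists if $w_0$ is replaced by $(1-\epsilon)w_0+\epsilon$ with $\epsilon>0$ small. That datum is a diffeomorphism. Since $w(\cdot,t)$ has mean one, it changes sign, which proves the first claim.

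For the second claim, Corollary \ref{c:plateau} shows that $u(t)$ converges in $C^1$ to a half-harmonic map of degree one. Half-harmonic maps into $\Sp^1$ are finite Blaschke products or their conjugates \cite{MiS}. So the limit is a M\"obius map, and $u(t)$ is a diffeomorphism for large $t$.
\end{proof}

\end{document}
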